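# Kesten's theorem in several parameters and the infinitely divisible regenerative sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a perfect regenerative set is infinitely divisible for intersection if and only if it is a Mandelbrot random cutout set. The only other infinitely divisible regenerative sets are the lattice cutouts. This answers a question left open by the 1985 work of Fitzsimmons, Fristedt and Shepp. The main tool extends Kesten's theorem on hitting points to arbitrary additive Lévy processes. It also decides when independent perfect regenerative sets intersect and when a Lévy process has $k$-multiple points. None of these results assumes the existence of a potential density.

## 1. Results

### 1.1. Infinitely divisible regenerative sets

A *regenerative set* $R\subset[0,\infty)$ is the closed range of a possibly killed subordinator started at $0$. It is *discrete* if the subordinator is compound Poisson (the zero process included), and *perfect* otherwise. It is *trivial* if $R=\{0\}$ a.s. Its *renewal measure* $V$ is the expected occupation measure of the subordinator. The law of $R$ determines $V$ up to a constant factor, and $V$ determines the law of $R$.

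Intersections of independent regenerative sets are regenerative [2, 6]. An *$n$-th root* of $R$ is a regenerative set, $n$ independent copies of which have an intersection distributed as $R$. The set $R$ is *infinitely divisible* if it has an $n$-th root for every $n$.

Let $\mu$ be a measure on $(0,\infty]$ with $\bar\mu(x)=\mu((x,\infty])<\infty$ for $x>0$. Mandelbrot's *cutout set* [17] is
$$[0,\infty)\setminus\bigcup_i(t_i,t_i+x_i),$$
where the $(t_i,x_i)$ form a Poisson process of intensity $dt\otimes\mu$. Put
$$v_\mu(x)=\exp\int_x^1\bar\mu(s)\,ds. \tag{1}$$
Fitzsimmons, Fristedt and Shepp [7] proved that the cutout set is trivial if $\int_0^1v_\mu=\infty$, and is otherwise regenerative with renewal density $v_\mu$.

A *lattice cutout set* is obtained in the same way from $\delta\mathbb Z_+$, for some $\delta>0$. Here $dt$ is replaced by counting measure on $\delta\mathbb Z_+$, and $\mu$ is a finite measure on $\{2\delta,3\delta,\dots,\infty\}$. Both kinds of cutout set are infinitely divisible: replace $\mu$ by $\mu/n$.

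Kendall [11, 12] proved the converse for renewal sequences and for standard $p$-functions, which correspond to sets of positive Lebesgue measure. The general converse is recorded as open by Molchanov [18, Open problem 2.24, p. 334]. It is recalled by Foucart and Uribe Bravo [9, §2.3], who showed that zero sets of continuous-state branching processes with immigration are cutout sets.

**Theorem A.** *For a nontrivial regenerative set $R$ the following are equivalent.*

1. *$R$ is infinitely divisible.*
2. *$R$ has an $n$-th root for infinitely many $n$.*
3. *$R$ has the law of a cutout set (if $R$ is perfect) or of a lattice cutout set (if $R$ is discrete).*

The main obstacle is that the roots could have singular renewal measures, to which the known intersection criteria do not apply. We remove it by a general theorem on hitting points.

### 1.2. Hitting points

Let $X_1,\dots,X_N$ be independent Lévy processes in $\mathbb R^d$, with $\mathbb Ee^{i\xi\cdot X_j(t)}=e^{-t\Psi_j(\xi)}$. The associated *additive Lévy process* is $X(t)=X_1(t_1)+\dots+X_N(t_N)$. Set
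$$U=\int_{\mathbb R_+^N}e^{-|t|_1}\,\mathbb P(X(t)\in\cdot)\,dt,\qquad K(\xi)=\prod_{j=1}^N\operatorname{Re}\frac1{1+\Psi_j(\xi)}.$$

The vectors $\xi$ for which every $\xi\cdot X_j$ is compound Poisson form a linear space. Let $W$ be its orthogonal complement, and call $X$ *nondegenerate* if $W=\mathbb R^d$. Lebesgue measure on a zero-dimensional space means the unit mass. For $x\in\mathbb R^d$, let $G_x$ be the interior, relative to $x+W$, of the support of the restriction $U|_{x+W}$. In the nondegenerate case $G_x$ is simply the interior of $\operatorname{supp}U$.

**Theorem B.** *For every additive Lévy process and every $x\in\mathbb R^d$, the following are equivalent.*

- (a) *$\mathbb P\big(X(t)=x\text{ for some }t\in(0,\infty)^N\big)>0$.*
- (b) *$\mathbb P\big(x\in\overline{X([a,b)^N)}\big)>0$ for some $0<a<b<\infty$.*
- (c) *$\int_WK(\xi)\,d\xi<\infty$ and $x\in G_x$.*

*Moreover, if $\int_WK<\infty$, then $U|_{x+W}$ is equivalent to Lebesgue measure on $G_x$.*

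For $N=1$ the criterion is Kesten's theorem [13]; see also Bretagnolle [3]. For general $N$, the range has positive expected Lebesgue measure if and only if $\int_{\mathbb R^d}K<\infty$. This was proved by Khoshnevisan, Xiao and Zhong [15] under a sector condition, and without it by Khoshnevisan and Xiao [14] and Yang [22]. When the integral diverges, these results show that *almost every* point is missed. To reach a *specified* point, they assume a potential density. Passing from almost every point to every point is the difficult part of Kesten's theorem, and it is what intersection problems require.

### 1.3. Intersections and multiple points

**Theorem C.** *Let $R_1,\dots,R_k$, $k\ge2$, be independent perfect regenerative sets. Let $\Psi_j$ be the characteristic exponents of their subordinators, with the killing removed.*

(i) *The set $\bigcap_jR_j$ is nontrivial if and only if*
$$\int_{\xi_1+\dots+\xi_k=0}\ \prod_{j=1}^k\operatorname{Re}\frac1{1+\Psi_j(\xi_j)}\;d\xi_1\cdots d\xi_{k-1}<\infty. \tag{2}$$

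(ii) *If the $R_j$ have a common renewal measure $V$, this holds if and only if $V$ has a density $v$ with $\int_0^1v^k<\infty$. The intersection is then perfect, with renewal density $v^k$.*

The intersection problem was studied by Hawkes [10] and Bertoin [2] under regularity assumptions on renewal densities. For two sets, Khoshnevisan and Xiao [14], who settled a conjecture of Bertoin, and Yang [22, Theorem 2.6] obtained the criterion when one of the subordinators has a potential density.

A Lévy process has *$k$-multiple points* if $X(t_1)=\dots=X(t_k)$ for some $0<t_1<\dots<t_k$. By independence of increments on disjoint intervals, this has probability $0$ or $1$.

**Theorem D.** *Let $X$ be any Lévy process in $\mathbb R^d$ and let $k\ge2$. Then $X$ has $k$-multiple points if and only if $U|_W$ has support $W$ and a density in $L^k(W)$.*

*For nondegenerate $X$, this means that no projection $\xi\cdot X$ with $\xi\ne0$ is a subordinator, and that $U$ has a density $u$ with $\int_{|x|<1}u^k<\infty$.*

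In particular, a nondegenerate Lévy process whose potential measure is not absolutely continuous has no double points. The $L^k$ criterion is the Hendricks–Taylor conjecture. For processes having a potential density that satisfies a positivity condition, it was established through the work of Evans [4], Le Gall, Rosen and Shieh [16], and Fitzsimmons and Salisbury [8]; see also [14, 22].

### 1.4. Method

We bound the probability of hitting a small ball from a uniformly distributed starting point, using the multiparameter martingale method of [14, 15]. The new step is this: if $\int K=\infty$ and some point is nevertheless hit, then a sublevel set of the exponents yields an infinite *approximate subgroup* of $\mathbb Z^d$. The deduction uses Ruzsa's covering argument [21, Chapter 2]. By a theorem of Schreiber [20] (see also Fish [5]), such a set comes within bounded distance of every point of some line. The exponents are then bounded on that line, so the process is degenerate.

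Standard facts on Lévy processes are taken from [1, 19]. Probability spaces are complete, so hitting events are measurable. We write $\sim$ for equivalence of measures.

## 2. Preliminaries

Put $D=\prod_j|1+\Psi_j|$ and $\rho=\max_j|\Psi_j|^{1/2}$. Since $\operatorname{Re}\Psi_j\ge0$,
$$\max(1,\rho^2)\le D\le(1+\rho^2)^N,\qquad D^{-2}\le K\le1,\qquad|\hat U|=1/D. \tag{3}$$

For any characteristic exponent $\Psi$, the functions $|\Psi|^{1/2}$ and $(\operatorname{Re}\Psi)^{1/2}$ are continuous, even and subadditive. Hence so is $\rho$. Also, $K$ is comparable to $\prod_j(1+\operatorname{Re}\Psi_j)(1+|\Psi_j|)^{-2}$. This gives the following stability property.

**(S)** $K(\xi)$ changes by at most a constant factor if $\xi$ is moved a bounded distance, or if bounded characteristic exponents are added to the $\Psi_j$.

A real Lévy process is compound Poisson exactly when its exponent is bounded. Thus $X$ is nondegenerate exactly when $\rho$ is unbounded on every line through $0$.

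Extend each $X_j$ to a càdlàg process on $\mathbb R$ with stationary independent increments, and define
$$O=2^{-N}\int_{\mathbb R^N}e^{-|t|_1}\delta_{X(t)}\,dt,\qquad Q=\mathbb EO.$$

**Lemma 1** (cf. [14, 15]). *We have $\hat Q=K$ and $\mathbb E|\hat O|^2\le K$. If $\int_{\mathbb R^d}K<\infty$, then $O$ is a.s. absolutely continuous. In that case $U$ is absolutely continuous, and the image under $X$ of any nonempty open box a.s. has positive Lebesgue measure.*

*Proof.* The first identity is immediate. Let $z_j=(1+\Psi_j(\xi))^{-1}$. Since $\int e^{-|s|-|s-r|}ds=(1+|r|)e^{-|r|}$,
$$\mathbb E|\hat O(\xi)|^2=\prod_j\tfrac12\operatorname{Re}(z_j+z_j^2).$$
Each factor is a second moment and so is nonnegative. Also $\operatorname{Re}z_j^2\le|z_j|^2\le\operatorname{Re}z_j$. This proves the inequality. The rest follows from Plancherel's theorem and $U\le2^NQ$. ∎

Let $\Sigma=\operatorname{supp}U$. The measure $U$ is the law of $X$ at a vector of independent exponential times, and $U*U$ is its law at independent Gamma$(2)$ times. So $U*U\sim U$, and $\Sigma$ is a semigroup. By right continuity, a.s. $X(t)\in\Sigma$ for all $t\in\mathbb R_+^N$. In particular $0\in\Sigma$.

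**Lemma 2.** *Suppose $U$ has a density $u$, and let $G=\{u*u>0\}$. Then $u*u$ is lower semicontinuous, $U$ is equivalent to Lebesgue measure on $G$, and*
$$\overline G=\Sigma,\qquad G=G+G=G+\Sigma=\operatorname{int}\Sigma.$$

*Proof.* The function $u*u$ is the increasing limit of the continuous functions $(u\wedge m)*u$, so $G$ is open. Since $U*U\sim U$, the sets $\{u>0\}$ and $G$ agree up to a null set. Hence $\overline G=\Sigma$, and $u*u(x)>0$ exactly when $G\cap(x-G)\ne\emptyset$. That is, $G=G+G$. Since $G$ is open, $G+\overline G=G+G$. Finally, if $x\in\operatorname{int}\Sigma$, then $x-g\in\Sigma$ for some $g\in G$ close to $0$, so $x\in G$. ∎

The next lemma is the case of Schreiber's theorem that we need. We include a short proof.

**Lemma 3.** *Let $\Lambda=-\Lambda\subset\mathbb Z^d$ be infinite, and suppose $\Lambda+\Lambda\subset\Lambda+F$ with $F$ finite. Then there is a subspace $L\ne\{0\}$ of $\mathbb R^d$ with $\sup_{p\in L}\operatorname{dist}(p,\Lambda)<\infty$.*

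*Proof.* Define $L$ by $L^\perp=\{e:\sup_{b\in\Lambda}|e\cdot b|<\infty\}$. Then $\Lambda$ lies within bounded distance of $L$, so $L\neq\{0\}$. Let $r=\max_{f\in F}|f|$.

For $p\in L$, take a nearest point $a\in\Lambda$ and put $y=p-a$. For each $b\in\Lambda$, the point $a+b$ is within $r$ of $\Lambda$, so $|y-b|\ge|y|-r$. When $|y|\ge r$, squaring gives
$$2\,y\cdot b\le|b|^2+2r|y|.$$
Suppose $|y|\to\infty$ along some sequence of points $p$. Since $\operatorname{dist}(y,L)$ is bounded, a subsequence of $y/|y|$ converges to a unit vector $e\in L$. This vector satisfies $e\cdot b\le r$ for all $b\in\Lambda$. By symmetry of $\Lambda$ we get $e\in L^\perp$, a contradiction. ∎

## 3. Proof of Theorem B

### 3.1. An estimate on the torus

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^d$, with Haar probability measure $m$. Consider the Fejér kernel
$$f_n(y)=\prod_{i=1}^d\frac{\sin^2(ny_i/2)}{n\sin^2(y_i/2)}=\sum_{\xi\in\mathbb Z^d}w_n(\xi)\cos(\xi\cdot y),\qquad w_n(\xi)=\prod_{i=1}^d\Big(1-\frac{|\xi_i|}n\Big)_+,$$
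and put
$$Z_n=\sum_{\xi\in\mathbb Z^d}w_n(\xi)K(\xi)=\int f_n\,dQ.$$
The double-angle formula gives $f_{2n}\le2^df_n$, so
$$Z_{2n}\le2^dZ_n. \tag{4}$$

Let $B_n=\{y:|y|_\infty<1/(dn)\}\subset\mathbb T$. If $y\in B_n$ and $w_n(\xi)>0$, then $\cos(\xi\cdot y)\ge1/2$. Since $\sum w_n=n^d$, we obtain
$$Q*f_n\ge Z_n/2\ \text{ on }B_n,\qquad\int_{B_n}f_n\,dm\ge c_d>0. \tag{5}$$

Fix $b>0$. Let $h_n(y)$ be the probability that $X(t)\bmod2\pi$ belongs to $y+B_n$ for some $t\in[0,b)^N$. Below, constants $C$ do not depend on $n$.

**Lemma 4.** $\displaystyle\int h_n\,dm\le C/Z_n$.

*Proof.* Let $\theta_1,\dots,\theta_N$ be independent and uniform on $\mathbb T$, independent of $X$. Put $Y_j(s)=\theta_j+X_j(s)\bmod2\pi$ and $Y(t)=\sum_jY_j(t_j)$. Then $\int h_n\,dm$ is the probability that $Y$ visits $B_n$ on $[0,b)^N$. Define
$$S=2^{-N}\int_{\mathbb R^N}e^{-|s|_1}f_n(Y(s))\,ds.$$
By Parseval's identity and Lemma 1,
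$$\mathbb ES^2=\sum_\xi w_n(\xi)^2\,\mathbb E|\hat O(\xi)|^2\le Z_n.$$

Let $\mathcal F_j^+(s)=\sigma(Y_j(r):r\le s)$ and $\mathcal F_j^-(s)=\sigma(Y_j(r):r\ge s)$. For each $s$, the variable $Y_j(s)$ is independent of the entire process $X_j$. Therefore $\mathcal F_j^\pm(s)$ is independent of the increments $(X_j(s+r)-X_j(s))_{\pm r\ge0}$.

For $\sigma\in\{+,-\}^N$, put
$$M^\sigma(t)=\mathbb E\Big[S\,\Big|\,\bigvee_j\mathcal F_j^{\sigma_j}(t_j)\Big].$$
The $Y_j$ are independent, so this conditional expectation is a product of $N$ conditional expectations, each acting on one factor of a product space. Applying Doob's inequality in each factor (Cairoli's inequality) gives
$$\Big\|\sup_{t\in\mathbb Q^N}M^\sigma(t)\Big\|_2\le2^N\|S\|_2.$$

Let $t\in[0,b)^N$. In $M^\sigma(t)$, keep only the part of $S$ in which $s-t$ lies in the orthant of sign $\sigma$, and use $e^{-|s|_1}\ge e^{-Nb}e^{-|s-t|_1}$. Summing over the orthants gives
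$$\sum_\sigma M^\sigma(t)\ge e^{-Nb}\,(Q*f_n)(Y(t))\quad\text{a.s.}$$
If $Y$ visits the open set $B_n$ on $[0,b)^N$, then by right continuity it does so at a rational $t$. By (5), the sum is at least $e^{-Nb}Z_n/2$ at that $t$. Chebyshev's inequality bounds the probability by $C\,\mathbb ES^2/Z_n^2\le C/Z_n$. ∎

### 3.2. From almost every point to every point

**Proposition 5.** *If $X$ is nondegenerate and (b) holds for some $x$, then $\int_{\mathbb R^d}K<\infty$.*

*Proof.* Suppose $\int K=\infty$. By (S), $\sum_{\mathbb Z^d}K=\infty$, so $Z_n\to\infty$.

*Step 1: a Fourier inequality.* Take $a,b$ as in (b). For $y\in\mathbb T$, let $H(y)$ be the probability that $y$ lies in the closure of $X([0,b)^N)\bmod2\pi$. For $z\in B_n$, the set $y-z+B_n$ is a neighbourhood of $y$, so $H(y)\le h_n(y-z)$. By (5),
$$H\le c_d^{-1}\,f_n*h_n\quad\text{everywhere on }\mathbb T.$$

Let $\gamma$ be a vector of $N$ independent Gamma$(3)$ variables, independent of $X$. Then $X(\gamma)$ has law $U^{*3}$, and $X(\gamma+\cdot)-X(\gamma)$ is a copy of $X$ on $\mathbb R_+^N$ independent of $X(\gamma)$. On the event $\gamma\in[0,a]^N$ we have $[a,b)^N\subset\gamma+[0,b)^N$. So (b) implies $(U^{*3}*H)(x)>0$. By Lemma 4 and (3),
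$$(U^{*3}*H)(x)\le C\,\|U^{*3}*f_n\|_\infty\int h_n\,dm\le\frac C{Z_n}\sum_\xi\frac{w_n(\xi)}{D(\xi)^3}\le\frac C{Z_n}\sum_\xi\frac{w_n(\xi)K(\xi)}{D(\xi)}.$$
Hence there is $c\in(0,1)$ such that $\sum w_nK/D\ge2cZ_n$ for all $n$.

Put $A=\{\xi\in\mathbb Z^d:D(\xi)\le1/c\}$ and $I_n=\mathbb Z^d\cap[-n,n]^d$. The terms with $\xi\notin A$ contribute at most $cZ_n$ to the last sum, and every term is at most $1$. Therefore
$$|A\cap I_n|\ge cZ_n\quad\text{for all }n. \tag{6}$$
In particular $A$ is infinite. It is also symmetric and contains $0$.

*Step 2: an approximate subgroup.* Write $jA$ for the $j$-fold sumset of $A$. By (3) and subadditivity, $\rho$ is bounded on $5A$, so $K$ is bounded below there. Since $w_{4n}\ge2^{-d}$ on $I_{2n}$, (4) and (6) give a constant $C_0$ such that, for all $n$,
$$|5A\cap I_{2n}|\le CZ_{4n}\le C_0\,|A\cap I_n|. \tag{7}$$

Let $F\subset4A$ be a finite set such that the translates $f+A$, $f\in F$, are disjoint. Choose $n$ with $F\subset I_n$. The sets $f+(A\cap I_n)$ are disjoint subsets of $5A\cap I_{2n}$, so (7) gives $|F|\le C_0$.

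We may therefore take $F$ maximal. For every $g\in4A$, the set $g+A$ then meets some $f+A$, whence $4A\subset F+2A$. Thus $\Lambda=2A$ satisfies the hypotheses of Lemma 3.

The function $\rho$ is continuous, subadditive and bounded on $\Lambda$. It is therefore bounded on the subspace $L\ne\{0\}$ given by Lemma 3. This contradicts nondegeneracy. ∎

### 3.3. Completion of the proof

Clearly (a) implies (b).

**The nondegenerate case.** If $\int K<\infty$, Lemmas 1 and 2 show that $U$ has a density $u$ and is equivalent to Lebesgue measure on $G=\operatorname{int}\Sigma$. This is the last assertion of the theorem.

Assume (b). Then $\int K<\infty$ by Proposition 5. Restart $X$ at an independent vector $\tau$ of independent exponential times. With positive probability, $x-X(\tau)$ lies in the closed range of the restarted process, and hence in $\Sigma$. Since $X(\tau)\in G$ a.s., we get $x\in G+\Sigma=G$. This is (c).

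Assume (c), and put $h(y)=\mathbb P(y\in X((0,\infty)^N))$. By Fubini's theorem, $X((0,\infty)^N)\cap\{h=0\}$ is a.s. Lebesgue-null. Since $O$ is absolutely continuous, it follows that $U(h=0)=0$. So $h>0$ a.e. on $\{u>0\}$. Restarting at $\tau$ gives
$$h(x)\ge\int u(x-y)h(y)\,dy,$$
which is positive because $u*u(x)>0$. This is (a).

**The general case.** The projection of $X_j$ on $W^\perp$ is compound Poisson. Let $J_j$ be the sum of the jumps of $X_j$ that do not lie in $W$. Then
$$X_j=Y_j+J_j, \tag{8}$$
where $J_j$ is compound Poisson, $Y_j$ takes values in $W$, and all these processes are independent. The additive process $Y$ is nondegenerate in $W$, so the theorem holds for it (trivially if $W=\{0\}$). By (S), its kernel is comparable to $K$ on $W$. Write $U_Y$ and $U_J$ for the potential measures of $Y$ and $J$. Let $G_Y$ be the interior in $W$ of $\operatorname{supp}U_Y$, and let $S_x=\operatorname{supp}(U_J|_{x+W})$.

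For every $t\in(0,\infty)^N$, the law of $J(t)$ is equivalent to $U_J$. Hence
$$U|_{x+W}\sim(U_J|_{x+W})*U_Y.$$
Suppose $\int_WK<\infty$. Then this measure is equivalent to $U_J(y-G_Y)\,dy$ on $x+W$, and hence to Lebesgue measure on the relatively open set $S_x+G_Y$. If $y$ is relatively interior to the closure of that set, then $y-G_Y$ meets $S_x+G_Y$, because $0\in\overline{G_Y}$. So $y\in S_x+G_Y+G_Y=S_x+G_Y$. Thus $G_x=S_x+G_Y$, which proves the last assertion.

Assume (b). The process $J$ takes finitely many values on $[a,b)^N$, each on a set of positive measure. So a.s. those of its values that lie in $x+W$ lie in $S_x$. Conditioning on $J$, we find $s\in S_x$ such that $Y$ satisfies (b) at $x-s$. Therefore $\int_WK<\infty$ and $x\in S_x+G_Y$, which is (c).

Assume (c). Then $U_J(x-G_Y)>0$. Hence there are a box $[a,b]^N$ with $a>0$ and a $U_J$-positive set of points $s$ such that $Y$ hits $x-s$ in this box with positive probability. Independently of $Y$, with positive probability $J$ is constant on the box and its value lies in that set. This gives (a). ∎

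## 4. Multiple points

Let $X_1,\dots,X_k$ be independent nondegenerate Lévy processes in $\mathbb R^d$, $k\ge2$. Their *difference process* is
$$\Delta(t)=\big(X_{j+1}(t_{j+1})-X_j(t_j)\big)_{1\le j<k}.$$
It is an additive Lévy process in $(\mathbb R^d)^{k-1}$ with exponents $\Psi_j(\eta_{j-1}-\eta_j)$, where $\eta_0=\eta_k=0$. So it is nondegenerate, and the integral of its kernel is the integral in (2), with $\xi_j\in\mathbb R^d$.

**Lemma 6.** *Suppose the $X_j$ are copies of one Lévy process $X$ with potential measure $U$. Then (2) holds if and only if $U$ has a density in $L^k$. It suffices that the restriction of $U$ to a neighbourhood of $0$ has such a density.*

*Proof.* Let $\check U$ be the reflection of $U$. Here $Q=(U+\check U)/2$ and $K=\operatorname{Re}(1+\Psi)^{-1}$. For a Gaussian approximate identity $\phi_\varepsilon$,
$$\int(Q*\phi_\varepsilon)^k\,dx=(2\pi)^{-d(k-1)}\int_{\xi_1+\dots+\xi_k=0}\prod_jK(\xi_j)\,e^{-\varepsilon|\xi_j|^2}.$$
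By monotone convergence, (2) holds exactly when $Q*\phi_\varepsilon$ is bounded in $L^k$. This is equivalent to $Q$ having a density in $L^k$, and hence to $U$ having one.

For the last assertion, let $B$ be a closed cube centred at $0$ such that $U|_{B+B}$ has a density in $L^k$. For a translate $B'$ of $B$ with entrance time $T$, put $\nu_{B'}=\mathbb E[e^{-T};X(T)\in\cdot\,]$. The strong Markov property gives
$$U|_{B'}\le\nu_{B'}*(U|_{B+B}),\qquad\nu_{B'}(\mathbb R^d)\,U(B)\le U(B'+B).$$
Since $U(B)>0$, the masses of the $\nu_{B'}$ are summable over a tiling of $\mathbb R^d$. Summing the first inequality over the tiling proves the claim. ∎

**Proof of Theorem D.** If $W=\{0\}$, both conditions hold trivially. Otherwise write $X=Y+J$ as in (8). Let $J$ have Lévy measure $\nu$, of total mass $\lambda$, and put $U'=\int_0^\infty e^{-(1+\lambda)t}\,\mathbb P(Y(t)\in\cdot)\,dt$. The first-jump decomposition and the resolvent equation give
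$$U=U'*(\delta_0+\nu*U),\qquad U_Y=U'*(\delta_0+\lambda U_Y).$$
Hence $U|_W$ is absolutely continuous on $W$, or has a density in $L^k(W)$, exactly when $U_Y$ has the same property.

We use the following decoupling. Given $\delta>0$ and independent standard exponential variables $e_j$, independent of $X$, set $s_1=e_1$ and $s_{j+1}=s_j+\delta+e_{j+1}$. The pieces $Y_j(r)=Y(s_j+r)-Y(s_j)$, $0\le r\le\delta$, are independent copies of $Y$ on $[0,\delta]$. The gaps $\Gamma_j=Y(s_{j+1})-Y(s_j+\delta)$ have law $U_Y$, and are independent of each other and of the pieces. If $\Delta$ is the difference process of the pieces, then
$$Y(s_{j+1}+r_{j+1})-Y(s_j+r_j)=\Delta_j(r)+Y_j(\delta)+\Gamma_j. \tag{9}$$
The same construction applies to $X$, with gaps of law $U$.

*Sufficiency.* By Lemmas 6 and 1, $\Delta((0,\delta)^k)$ a.s. has positive Lebesgue measure in $W^{k-1}$. Since $U_Y$ is absolutely continuous, Lemma 2 applies to it. The computation in §3.3 then shows that $U|_W$ is equivalent to Lebesgue measure on the relative interior of its support, which is $W$.

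Apply the construction to $X$. With positive probability, and independently of the $Y_j$ and the gaps, $J$ does not jump during any piece. Given the pieces, the vector of gaps then has positive probability of lying in $-(Y_j(\delta))_{j<k}-\Delta((0,\delta)^k)$. By (9) for $X$, this produces a $k$-multiple point.

*Necessity.* The process has double points. So for some fixed $s>0$, with positive probability $X(t_1)=X(t_2)$ for some $0<t_1<s<t_2$. The processes
$$X'(r)=X(s)-X((s-r)-)\quad(r<s),\qquad X''(r)=X(s+r)-X(s)$$
are independent copies of $X$, and $X(t_2)-X(t_1)=X'((s-t_1)-)+X''(t_2-s)$. Thus the additive process formed from two copies of $X$ satisfies (b) at $0$. Its potential measure is $U*U\sim U$.

By Theorem B, the semigroup $\operatorname{supp}(U|_W)$ contains a neighbourhood of $0$ in $W$, so it equals $W$. The same theorem shows that $U|_W$ is absolutely continuous. Hence so is $U_Y$.

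Now condition on $J$, which takes countably many values. We obtain deterministic $y_1,\dots,y_{k-1}\in W$ such that, with positive probability, there are $0<t_1<\dots<t_k$ with
$$Y(t_{j+1})-Y(t_j)=y_j\qquad(1\le j<k).$$
For small enough $\delta$, with positive probability such times also satisfy $t_j\in(s_j,s_j+\delta)$ for all $j$. The gaps $\Gamma_j$ have a joint density and are independent of the pieces. So (9) shows that $\Delta((0,\delta)^k)$ has positive Lebesgue measure with positive probability. By Fubini's theorem, $\Delta$ hits some fixed point with positive probability. Theorem B and Lemma 6 show that $U_Y$, and hence $U|_W$, has a density in $L^k(W)$.

*The nondegenerate form.* Local and global integrability of $u^k$ are equivalent by Lemma 6. If some $\xi\cdot X$ with $\xi\neq0$ is a subordinator, then $\Sigma\ne\mathbb R^d$. If none is, the open semigroup $G$ of Lemma 2 lies in no half-space $\{\xi\cdot x\ge0\}$. So $0=\sum a_ig_i$ for some $a_i>0$ and $g_i\in G$. Moving the $g_i$ slightly along their rays makes the $a_i$ rational. Clearing denominators gives $0\in G$, so $G=\mathbb R^d$. ∎

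## 5. Intersections of regenerative sets

A subordinator that is not compound Poisson is strictly increasing. The closed semigroup $\Sigma$ therefore has arbitrarily small positive elements, so $\Sigma=[0,\infty)$.

**Proof of Theorem C(i).** The lifetimes are independent of the unkilled subordinators and exceed any given bound with positive probability. We may therefore remove the killing.

The potential measure of the difference process $\Delta$ has support $\mathbb R^{k-1}$. If (2) holds, Theorem B shows that $\Delta$ hits $0$ on $(0,\infty)^k$ with positive probability. This gives a positive common point of the ranges. Conversely, a positive common point of the closed ranges equals $X_j(t_j)$ or $X_j(t_j-)$, with $t_j>0$, for each $j$. So if the intersection is nontrivial, $\Delta$ satisfies (b) at $0$, and (2) follows. ∎

By a linear time change, which multiplies $V$ by a constant, we may assume that the killing rate $\kappa$ is at most $1/2$. Let $U$ be the potential measure of the unkilled subordinator $X$. Since $V=\int_0^\infty e^{-\kappa t}\,\mathbb P(X(t)\in\cdot)\,dt$ and $te^{-t}\le e^{-t/2}$,
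$$V=U+(1-\kappa)\,U*V,\qquad V\ge U*U. \tag{10}$$

**Proof of Theorem C(ii).** If $V$ has a density in $L^k[0,1]$, then so does $U\le V$, and (2) holds by Lemma 6. Conversely, if (2) holds, then $U$ has a density in $L^k$. Multiply the first identity in (10) by $e^{-x/k}$, and note that $e^{-x/k}V(dx)$ is a finite measure. This shows that $V$ has a density $v$ with
$$\int_0^\infty e^{-x}v(x)^k\,dx<\infty.$$
Assume this from now on, and set $v=0$ on $(-\infty,0)$. It remains to identify the renewal measure $V_R$ of $R=\bigcap_jR_j$.

*Step 1: regeneration.* Let $X_j$ be the killed subordinators, with cemetery state $\infty$. Fix $t>0$ and put $T=\inf(R\cap[t,\infty))$. On $\{T<\infty\}$ put $\tau_j=\inf\{s:X_j(s)\ge T\}$, and otherwise put $\tau_j=\infty$.

We claim that $X_j(\tau_j)=T$ a.s. on $\{T<\infty\}$. Condition on the closed set $F=[t,\infty)\cap\bigcap_{i\ne j}R_i$. Let $\sigma_n$ be the entrance time of $X_j$ into the open $1/n$-neighbourhood of $F$. On $\{T<\infty\}$ we have $\sigma_n\le\tau_j<\infty$ and $X_j(\sigma_n)\le T$. By quasi-left-continuity, $X_j(\lim\sigma_n)=\lim X_j(\sigma_n)$. This point belongs to $F\cap R_j$ and is at most $T$, so it equals $T$. The claim follows.

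The event $\{\tau_j\le s_j\text{ for all }j\}$ says that the closures of the sets $X_j([0,s_j])$ have a common point in $[t,\infty)$. It depends only on the paths $X_j|_{[0,s_j]}$. The usual approximation of $(\tau_j)$ from above by dyadic vectors therefore gives the strong Markov property: conditionally on $T<\infty$, the processes $X_j(\tau_j+\cdot)-T$ are independent copies of the $X_j$, independent of $T$.

The same argument, applied to the single subordinator generating $R$, gives
$$\int_{[t,\infty)}e^{-x}\,V_R(dx)=\mathbb E[e^{-T}]\int_{[0,\infty)}e^{-x}\,V_R(dx). \tag{11}$$
We show that $v^k\,dx$ satisfies the same identity.

*Step 2: moment bounds.* Let $\ell_j$ be the occupation measure of $X_j$. Define a random measure on $[0,\infty)$ by
$$\alpha_\varepsilon(dx)=e^{-x}\prod_{j=1}^k\frac{\ell_j([x,x+\varepsilon])}\varepsilon\,dx.$$
In $L^k(\mathbb R,e^{-x}dx)$, as $\varepsilon\to0$,
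$$\varepsilon^{-1}V([x,x+\varepsilon])\to v(x),\qquad q_\varepsilon(x):=\varepsilon^{-1}V([x-\varepsilon,x+\varepsilon])\to2v(x).$$
By independence, $\mathbb E\alpha_\varepsilon\to e^{-x}v^k\,dx$ in total variation.

The Markov property gives
$$\mathbb E[\ell_j(A)\ell_j(B)]=\int_AV(B-a)\,V(da)+\int_BV(A-b)\,V(db).$$
Hence
$$\varepsilon^{-2}\,\mathbb E\big[\ell_j([x,x+\varepsilon])\,\ell_j([y,y+\varepsilon])\big]\le q_\varepsilon(x)q_\varepsilon(y-x)+q_\varepsilon(y)q_\varepsilon(x-y).$$
Raise this to the power $k$, use $(a+b)^k\le2^{k-1}(a^k+b^k)$, and integrate. For every $\eta\in(0,\infty]$ we obtain
$$\limsup_{\varepsilon\to0}\mathbb E\,(\alpha_\varepsilon\otimes\alpha_\varepsilon)\{|x-y|\le\eta\}\le C\int_0^\eta e^{-z}v(z)^k\,dz, \tag{12}$$
with $C$ independent of $\eta$. Taking $\eta=\infty$ shows that the total masses of the $\alpha_\varepsilon$ are bounded in $L^2$ for small $\varepsilon$.

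*Step 3: $\mathbb E\alpha_\varepsilon([t,T))\to0$.* Fix $\eta>0$ and $b>t$. Cover $[t,T)$ by
$$[t,(T-\eta)\wedge b],\qquad[T-\eta,T],\qquad[b,\infty),$$
omitting the middle interval when $T=\infty$.

The first interval is compact (possibly empty) and disjoint from $R$. The density of $\alpha_\varepsilon$ vanishes at $x$ unless $x$ is within $\varepsilon$ of every $R_j$. By compactness, the first interval a.s. has zero mass for all small $\varepsilon$. By uniform integrability, its expected mass tends to $0$.

The squared mass of the second interval is at most $(\alpha_\varepsilon\otimes\alpha_\varepsilon)\{|x-y|\le\eta\}$, which is controlled by (12). The expected mass of the third tends to $\int_b^\infty e^{-x}v^k$. Letting $\eta\to0$ and $b\to\infty$ completes the step.

*Step 4: conclusion.* By Step 1,
$$\mathbb E\alpha_\varepsilon([T,\infty))=\mathbb E[e^{-T}]\;\mathbb E\alpha_\varepsilon([0,\infty)).$$
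Letting $\varepsilon\to0$ and using Step 3 gives
$$\int_t^\infty e^{-x}v^k\,dx=\mathbb E[e^{-T}]\int_0^\infty e^{-x}v^k\,dx.$$
Comparison with (11) for all $t>0$ shows that $V_R$ is a constant multiple of $v^k\,dx$. In particular $V_R$ has no atom at $0$, so $R$ is perfect. ∎

## 6. Proof of Theorem A

The implications $3\Rightarrow1\Rightarrow2$ are clear. Assume that $R$ has a root $R^{(n)}$ for all $n$ in an infinite set of integers $n\ge2$. Limits in $n$ are taken along this set.

### 6.1. Perfect sets

If $R$ is perfect, so are its roots. By Theorem C(ii), $R$ has a renewal density $v$. After a linear time change, $R^{(n)}$ has renewal density $v_n=v^{1/n}$.

By (10) and Lemma 2, $v$ dominates a.e. a function that is lower semicontinuous and strictly positive on $(0,\infty)$. So $v$ is essentially bounded away from $0$ on compact subsets of $(0,\infty)$. Put
$$g_n=n(v_n-1),\qquad g=\log v.$$
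Then $g_n\le v-1$ and $g_n\downarrow g$ a.e.

By the strong Markov property, a renewal measure gives at least as much mass to $[0,1]$ as to $[1,2]$. Applied to $v_n$, this yields
$$\int_0^1g_n\ \ge\ \int_1^2g_n\ \ge\ \int_1^2g\ >\ -\infty.$$
By monotone convergence, $g$ is integrable near $0$. Thus $g_n\to g$ in $L^1[0,b]$ for every $b$.

Let $d_n$, $\kappa_n$ and $\Pi_n$ be the drift, killing rate and Lévy measure corresponding to $v_n$. Define a measure on $[0,\infty)$ by
$$\beta_n(dx)=d_n\delta_0(dx)+\big(\kappa_n+\Pi_n((x,\infty))\big)\,dx.$$
The Laplace exponent of the subordinator is $\lambda\int e^{-\lambda x}\beta_n(dx)$, and its reciprocal is the Laplace transform of $v_n$. Hence
$$\beta_n*v_n=1\quad\text{a.e. on }(0,\infty). \tag{13}$$

Since $v_n\to1$ a.e. and $v_n\le1+v$, the Laplace transform of $v_n$ tends to $1/\lambda$. So the Laplace transform of $\beta_n$ tends to $1$. By the continuity theorem, $\beta_n([0,x])\to1$ for every $x>0$. Thus $(\beta_n)$ is an approximate identity on each $L^1[0,b]$, and $\beta_n*g_n\to g$ in $L^1[0,b]$.

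On the other hand, (13) gives
$$(\beta_n*g_n)(x)=n\big(1-\beta_n([0,x])\big)\quad\text{for a.e. }x>0.$$
The right side is nonincreasing and convex, because $\beta_n$ has a nonincreasing density on $(0,\infty)$. A subsequence of these convex functions converges a.e. to the finite function $g$, and therefore converges everywhere on $(0,\infty)$. So $g$ has a nonincreasing convex version.

Minus the right derivative of this version is finite, nonnegative, nonincreasing and right-continuous. It is therefore the tail $\bar\mu$ of a measure $\mu$ on $(0,\infty]$. Consequently $v$ is a constant multiple of the function $v_\mu$ in (1). By the Fitzsimmons–Fristedt–Shepp theorem, $R$ has the law of the cutout set with cutting measure $\mu$.

### 6.2. Discrete sets

If $R$ is discrete and nontrivial, its roots are discrete by Theorem C(ii). Put
$$p(x)=\mathbb P(x\in R),\qquad p_n(x)=\mathbb P(x\in R^{(n)})=p(x)^{1/n},\qquad E=\{p>0\}.$$
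A discrete regenerative set has finitely many points in $[0,b]$ on average. So $\sum_{x\le b}p(x)<\infty$ for every $b$.

Write $R$ as an intersection of $n$ independent copies of $R^{(n)}$, and condition on the first copy. It is countable, and each of its points outside $E$ is a.s. missed by the second copy. Hence $R\subset E$ a.s., and so $E\ne\{0\}$.

Regeneration at $x$ gives, for $x,y\ge0$,
$$p(x+y)\ge p(x)p(y),\qquad1-p_n(x+y)\ge p_n(x)\big(1-p_n(y)\big).$$
The first inequality shows that $E$ is a semigroup. If $x\in E$, multiply the second by $n$ and let $n\to\infty$. This gives $p(y)\ge p(x+y)$. Hence $E$ is closed under nonnegative differences, and $p$ is nonincreasing on $E$.

So $E$ is the nonnegative half of a subgroup of $\mathbb R$. This subgroup cannot be dense, since $p$ is positive, nonincreasing and locally summable on $E$. Thus $E=\delta\mathbb Z_+$ for some $\delta>0$. Rescale so that $\delta=1$.

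What remains is Kendall's theorem on renewal sequences [11], which follows as in §6.1. Let $r_n(i)=\mathbb P(R^{(n)}\cap\{1,\dots,i\}=\emptyset)$. This is nonincreasing in $i$. We have $r_n(0)=1$, and $r_n(i)\le1-p_n(1)\to0$ for $i\ge1$. Decomposing at the last point of $R^{(n)}$ in $\{0,\dots,j\}$ gives $\sum_{i=0}^jr_n(i)p_n(j-i)=1$. Therefore
$$n\Big(1-\sum_{i=0}^jr_n(i)\Big)=\sum_{i=0}^jr_n(i)\;n\big(p_n(j-i)-1\big)\longrightarrow\log p(j).$$
The left side is nonincreasing and convex in $j$, so $\log p$ is too. Hence there is a finite measure $\mu$ on $\{2,3,\dots,\infty\}$ with
$$p(j)=\exp\Big(-\sum_{i=1}^j\bar\mu(i)\Big).$$
This is the probability that $j$ belongs to the lattice cutout set with cutting measure $\mu$. A regenerative subset of $\mathbb Z_+$ is determined in law by its renewal sequence, so $R$ has the law of that lattice cutout set. ∎
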